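\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\srb}{\mu_{\mathrm{SRB}}}
\DeclareMathOperator{\Diffeo}{Diffeo}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\title{Global rigidity for Anosov actions with simple spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
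We prove that, up to a finite cover, a smooth cone transitive Cartan action of $\R^\kappa$ on a closed manifold is either smoothly conjugate to an affine action, or is a smooth time change of an action which fibers over a three-dimensional Anosov flow. The Anosov elements are not assumed to be dense. The same conclusion holds if a single Anosov element has a dominated splitting into lines and no two Lyapunov exponents of the SRB measure are positively proportional. For these actions, the time changes by which Vinhage disproved the Katok--Spatzier conjecture are thus its only obstruction.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\M$ be a closed connected manifold and let $\tau:\R^\kappa\to\Diffeo(\M)$ be a smooth, locally free Anosov action, with invariant splitting $T\M=E_0\oplus E_u\oplus E_s$. Smooth means $C^\infty$, and $\tau$ is always assumed to be cone transitive (the definitions are in Section~\ref{sec:actions}). Guedes Bonthonneau, Guillarmou and Weich \cite{GGW} showed that $\tau$ has a unique SRB measure $\srb$. One of their motivations was the Katok--Spatzier conjecture, according to which an Anosov action with no rank one factor should be algebraic. In this form the conjecture is false: Vinhage \cite{Vin} found time changes of products of two three-dimensional Anosov flows which have no rank one factor and are not algebraic. We shall prove that, in a class of actions containing these examples, nothing else can go wrong.

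We say that $\tau$ has \emph{simple spectrum} if
\begin{enumerate}
\item[(S1)] $E_u$ and $E_s$ are direct sums of invariant H\"older line bundles $E_i$;
\item[(S2)] no two of the Lyapunov exponents $\chi_i\in(\R^\kappa)^*$ of $\srb$ along these lines are positively proportional.
\end{enumerate}
Condition (S1) holds as soon as one Anosov element has a dominated splitting of $E_u$ and $E_s$ into lines. Both conditions hold for \emph{Cartan actions}, that is, when the minimal non-trivial intersections of stable bundles of Anosov elements are one-dimensional. Indeed, given two such lines, some Anosov element expands one and contracts the other.

A real cocycle is called \emph{trivial} if it is cohomologous to a constant one, and a \emph{time change} of $\tau$ is an action of $\R^\kappa$ with the same orbits.

\begin{theorem}\label{thm:main}
Let $\tau$ be a smooth, cone transitive Anosov action of $\R^\kappa$ with simple spectrum. Then exactly one of the following holds.
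\begin{enumerate}
\item Up to a finite cover, $\tau$ is smoothly conjugate to an affine action on a compact homogeneous space, and every H\"older cocycle over every finite cover of $\tau$ is trivial.
\item There are a finite cover $\M'$ of $\M$, a smooth time change $\tau'$ of the lifted action, a smooth Anosov flow $\psi$ on a closed $3$-manifold $Y$, a smooth submersion $\pi:\M'\to Y$ and a non-zero linear form $\ell$ on $\R^\kappa$ such that
\[
\pi\circ\tau'(A)=\psi_{\ell(A)}\circ\pi\qquad\text{for all }A\in\R^\kappa .
\]
\end{enumerate}
\end{theorem}

In particular the conjecture holds for Cartan actions, once its hypothesis is made invariant under time changes.

\begin{corollary}\label{cor:cartan}
Let $\tau$ be a smooth, cone transitive Cartan action. If no smooth time change of a finite cover of $\tau$ has a smooth Anosov flow as a factor, then up to a finite cover $\tau$ is smoothly conjugate to an affine action.
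\end{corollary}

By \cite{Vin}, the time change cannot be omitted from either statement. Theorem~\ref{thm:main} also explains the non-smooth SRB measures pointed out in the introduction of \cite{GGW}: for actions with simple spectrum, they only occur in case (2).

Case (2) can be excluded by looking at finitely many periodic orbits. If $T$ is a compact orbit with period lattice $L(T)$, and $p\in T$, we call
\[
\big\{\,|\det d_p\tau(A)_{|E_i}|\ :\ A\in L(T)\big\}\subset\R_{>0}
\]
the \emph{multiplier group} of $T$ along $E_i$. The next result needs no assumption on $E_s$.

\begin{theorem}\label{thm:cocycle}
Let $\tau$ be a smooth, cone transitive Anosov action. Assume that $E_u$ is a direct sum of invariant H\"older line bundles $E_1,\dots,E_d$ whose exponents for $\srb$ are pairwise non-proportional, and that for each $i$ some compact orbit has a non-cyclic multiplier group along $E_i$. Then every H\"older cocycle over every finite cover of $\tau$ is trivial, and $\srb$ is smooth. If moreover $\tau$ has simple spectrum, then case (1) of Theorem~\ref{thm:main} holds.
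\end{theorem}

The closest earlier result is due to Spatzier and Vinhage \cite{SV}. They proved the Katok--Spatzier conjecture for cone transitive \emph{totally} Cartan actions, that is, Cartan actions whose Anosov elements are dense in $\R^\kappa$. The classification theorems on arbitrary manifolds in \cite{KaSp,KaSa,DX,DSVX} also assume that such elements are abundant, so that each coarse Lyapunov bundle has a well-defined Lyapunov hyperplane. Without this assumption the hyperplane depends on the invariant measure, and this is what happens in the examples of \cite{Vin}; see also \cite{MS} for a study of these time changes. With a single Anosov element, global rigidity is known for $\Z^\kappa$-actions on tori and nilmanifolds \cite{RH,RHW}, where a linear model is available from the start. Cocycle rigidity for the standard algebraic actions goes back to Katok and Spatzier \cite{KS94}.

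We use the theorem of \cite{SV} once, at the very end, to obtain the homogeneous structure in case (1). Our contribution is the dichotomy which precedes it: either all cocycles are trivial, which forces $\tau$ to be totally Cartan, or there is a factor as in (2). We prove nothing about actions whose exponents have multiplicities.

Let us describe the method. To a H\"older cocycle we attach a Gibbs measure close to $\srb$, whose unstable conditional measures are defined on every leaf and vary continuously. We show that they are products of measures on one-dimensional leaves. These leaves carry affine coordinates, so each point of $\M$ determines $d$ measures on $\R$. If all of them are Lebesgue measure, the cocycle is trivial. If one of them is not, it is a continuous function on $\M$ which the action changes only by dilations. It thus defines a rank one factor up to time change, which we then show to be a smooth Anosov flow.

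Several ingredients are borrowed. The construction of Gibbs measures is in the style of Margulis \cite{Mar}; compare \cite{CRH}. The study of leafwise measures along a Lyapunov hyperplane comes from \cite{KS96}. The product lemma adapts an argument of Einsiedler and Katok \cite{EK}, and the hyperplane is followed by synchronizing one Jacobian, as in \cite{KKRH}. Dense multiplier groups were used to prove absolute continuity on tori by Rodriguez Hertz \cite{RH}. For totally Cartan actions, rank one factors were constructed in \cite{SV} from the orbit closures of a hyperplane.

\medskip
\textbf{Outline of the paper.} Section~\ref{sec:prelim} fixes notation and constructs the Gibbs measures. In Section~\ref{sec:fol} we integrate the line bundles and build the affine coordinates. Section~\ref{sec:product} contains the product structure and the cocycle rigidity part of Theorem~\ref{thm:cocycle}. The factor is constructed in Section~\ref{sec:factor}, and the proofs are completed in Section~\ref{sec:end}.

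\section{Anosov actions, cocycles and Gibbs measures}\label{sec:prelim}

\subsection{Anosov actions}\label{sec:actions}
We write $\fa=\R^\kappa$ and $Ax=\tau(A)x$, and we denote by $E_0$ the bundle tangent to the orbits. An element $A_0\in\fa$ is \emph{Anosov} if there is a continuous invariant splitting $T\M=E_0\oplus E_u\oplus E_s$, with $E_u,E_s\neq0$, such that $\tau(tA_0)$ contracts $E_s$ and $\tau(-tA_0)$ contracts $E_u$ uniformly exponentially as $t\to+\infty$. We fix such an element. The bundles $E_u,E_s$ are H\"older and $\fa$-invariant. They are tangent to the unstable and stable foliations $W^u,W^s$, whose saturations by orbits are the weak foliations $W^{wu},W^{ws}$.

The action is \emph{cone transitive} if some point has a dense orbit under an open cone whose closure consists of $0$ and of Anosov elements. By Baire's theorem this follows from the positive transitivity of \cite{GGW}. It implies that the compact orbits, or \emph{periodic tori}, are dense \cite[Lemma 4.17]{SV}; see also \cite[Section 3]{Vin}. Until Section~\ref{sec:end} we only use this consequence, which passes to finite covers. All covers are connected.

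\begin{lemma}\label{lem:minimal}
A non-empty closed invariant set which is saturated by $W^u$, or by $W^s$, equals $\M$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be such a set, saturated by $W^u$. By the local product structure, the stable leaves through $\Lambda$ cover a neighbourhood $O$ of $\Lambda$. A periodic point of $O$ is recurrent under $\tau(tA_0)$ and converges to $\Lambda$, so it lies in $\Lambda$. Hence $O\subset\Lambda$, and $\Lambda$ is open and closed.
\end{proof}

In particular the weak unstable leaves of periodic tori are dense, and $\tau$ is transitive. By \cite[Theorem 1]{GGW} there is a unique invariant probability measure $\srb$ with absolutely continuous conditional measures along $W^u$, and it is ergodic.\footnote{In \cite{GGW} time runs backwards, so this is the measure attached there to the chamber of $-A_0$.} Its conditional densities are positive, so it has full support by Lemma~\ref{lem:minimal}.

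All foliations below are continuous. A foliation has \emph{uniformly smooth leaves} if its plaques are graphs of functions whose derivatives of each order are uniformly bounded. Uniformly smooth functions along the leaves are defined similarly. We will often use Journ\'e's theorem \cite{Jou}: \emph{a function which is uniformly smooth along two transverse complementary foliations with uniformly smooth leaves is smooth, with uniform bounds.} It has the following consequence \cite{KaSa}: \emph{if two transverse foliations with uniformly smooth leaves are topologically jointly integrable, the joint foliation has uniformly smooth leaves.} To see this, write a joint plaque as a graph over the sum of the two tangent spaces.

\subsection{Cocycles}
A \emph{cocycle} is a continuous map $\beta:\fa\times\M\to\R$ with $\beta(A+B,x)=\beta(A,Bx)+\beta(B,x)$. It is \emph{H\"older} if it is H\"older in $x$, locally uniformly in $A$. It is \emph{trivial} if $\beta(A,x)=\ell(A)+g(Ax)-g(x)$ with $\ell\in\fa^*$ and $g$ continuous. A cocycle which becomes trivial on a finite cover is trivial, as one sees by averaging $g$ over the fibers. We denote by $\mc J_u,\mc J_s$ the logarithms of the Jacobians of $\tau(A)$ along $E_u,E_s$.

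For a H\"older cocycle $\beta$ and $y\in W^u(x)$ we put
\[
\beta^u(x,y)=\lim_{t\to+\infty}\big(\beta(-tA_0,y)-\beta(-tA_0,x)\big),
\]
and we define $\beta^s$ on stable leaves in the same way with $+tA_0$. These functions satisfy $\beta^*(x,z)=\beta^*(x,y)+\beta^*(y,z)$. They are continuous and bounded on pairs at bounded leaf distance, and the cocycle identity gives
\begin{equation}\label{eq:hol}
\beta(A,y)-\beta(A,x)=\beta^*(x,y)-\beta^*(Ax,Ay),\qquad *\in\{u,s\}.
\end{equation}

If $\mu$ is an ergodic invariant measure, then for almost every $x$
\begin{equation}\label{eq:regular}
\beta(A,x)=\int\beta(A,\cdot)\,d\mu+o(|A|)\qquad\text{as }A\to\infty .
\end{equation}
Indeed, in a rational direction the Birkhoff limit is $\fa$-invariant, hence constant, and one concludes with the bound $|\beta(A,x)|\le C(1+|A|)$. We call $x$ \emph{regular} for $\mu$ if \eqref{eq:regular} holds for the finitely many cocycles under consideration. When no measure is named, it is $\srb$.

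\subsection{Gibbs measures}
A \emph{subfoliation} of $W^u$ is an $\fa$-invariant foliation $V$ with uniformly smooth leaves, each contained in an unstable leaf. Its leaves are simply connected, because $\tau(-tA_0)$ shrinks any compact piece into a plaque. We give $R_V=\{(x,y):y\in V(x)\}$ the locally compact topology in which the pairs at leaf distance at most $L$ form a compact subset of $\M\times\M$. Subfoliations of $W^s$ are defined in the same way.

\begin{Def}
A \emph{system} on $V$ is a family $m=(m_x)_{x\in\M}$, where $m_x$ is a Radon measure of full support on the leaf $V(x)$, such that
\begin{enumerate}
\item[(a)] $m_y$ is proportional to $m_x$ if $y\in V(x)$;
\item[(b)] $x\mapsto\int f(x,y)\,dm_x(y)$ is continuous for every $f\in C_c(R_V)$;
\item[(c)] $A_*m_x=e^{-c(A,x)}m_{Ax}$ for a cocycle $c$, called the \emph{Jacobian} of $m$.
\end{enumerate}
We say that $m$ \emph{gives the leafwise measures} of a measure $\mu$ if, in every foliation box, the conditional measures of $\mu$ on the plaques are the normalized restrictions of the $m_x$.
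\end{Def}

\begin{prop}\label{prop:gibbs}
Let $\beta$ be a H\"older cocycle. There are $P\in\fa^*$, a system $m$ on $W^u$ with Jacobian $\beta+P$, and an ergodic invariant probability measure $\mu_\beta$ of full support whose leafwise measures are given by $m$. They can be chosen so that $\mu_{\mc J_u+t\beta}\to\srb$ weakly as $t\to0$.
\end{prop}
\begin{proof}
\textbf{Step 1: an eigenmeasure.} Let $\mc P$ be the set of probability measures on $\M$ whose conditional measures on stable plaques have density proportional to $e^{-\beta^s(x,\cdot)}$ with respect to the leaf volume $L^s$. This set is convex and weakly compact. The operators
\[
\mc L_A\nu=A_*\big(e^{(\beta+\mc J_s)(A,\cdot)}\nu\big)
\]
satisfy $\mc L_A\mc L_B=\mc L_{A+B}$. By \eqref{eq:hol}, if $\nu$ has conditional densities proportional to $e^{(\rho-\beta^s)(x,\cdot)}$, then $\mc L_A\nu$ has conditional densities proportional to $e^{(\rho'-\beta^s)(x,\cdot)}$, where $\rho'(Ax,Ay)=\rho(x,y)$. Thus the cone over $\mc P$ is invariant.

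The Riemannian volume has continuous positive conditional densities \cite[Section 1.2]{GGW}, so it is of the above form with $\rho$ continuous and $\rho(x,x)=0$. The weak limits of its normalized images under $\mc L_{-tA_0}$, $t\to+\infty$, therefore lie in $\mc P$, and $\mc P\neq\emptyset$.

By the Schauder--Tychonoff theorem each $\mc L_A$ has an eigenvector in $\mc P$. The eigenvectors with a given eigenvalue form a compact convex set, and the cone over it is invariant under all the $\mc L_B$. Applying this successively to a countable dense set of elements, we obtain $\nu\in\mc P$ and $P\in\fa^*$ with $\mc L_A\nu=e^{-P(A)}\nu$ for all $A$. By Lemma~\ref{lem:minimal}, $\nu$ has full support.

\textbf{Step 2: the system.} Let $S$ be a small unstable plaque, and consider the box formed by the points $y\in W^s_{\rm loc}(Bx)$ with $x\in S$ and $|B|<\eps$. We claim that in this box
\begin{equation}\label{eq:nu}
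d\nu=e^{\beta(B,x)+P(B)-\beta^s(Bx,y)}\,dL^s(y)\,dB\,dn(x)
\end{equation}
for a unique measure $n$ on $S$. As $\nu\in\mc P$, we have $d\nu=e^{-\beta^s(z,y)}dL^s(y)\,d\lambda(z)$ for a unique measure $\lambda$ on the weak unstable plaque $\{z=Bx\}$. The eigenvalue equation and \eqref{eq:hol} give $\lambda(AU)=\int_Ue^{\beta(A,\cdot)+P(A)}d\lambda$. Hence $e^{-\beta(B,x)-P(B)}\lambda$ is invariant under translations in $B$, which proves the claim.

By uniqueness, the measures $n$ fit together into a Radon measure of full support on each unstable leaf, and
\begin{equation}\label{eq:n}
n(AU)=\int_Ue^{\beta(A,\cdot)+P(A)}\,dn .
\end{equation}
By \eqref{eq:nu}, the integral of a test function against $n$ is the integral against $\nu$ of a continuous function on $\M$, which depends continuously on the plaque. So $n$ varies continuously with the plaque, and also with the data $(\nu,\beta,P)$. By \eqref{eq:hol} and \eqref{eq:n}, the family $m_x=e^{\beta^u(x,\cdot)}n$ is a system with Jacobian $\beta+P$.

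\textbf{Step 3: the invariant measure.} Let $\mc Q$ be the set of probability measures whose leafwise measures are given by $m$. It is convex, weakly compact and $\fa$-invariant. To see that it is not empty, push forward by $\tau(tA_0)$ a probability measure $fm_x$, with $f$ continuous and compactly supported. The plaques of a fixed box have preimages of diameter tending to $0$. By uniform continuity of $f$, the image measure is therefore, in this box, at total variation distance $o(1)$ from a measure which is proportional to the system on each plaque. So its weak limits belong to $\mc Q$.

By the Markov--Kakutani theorem $\mc Q$ contains invariant measures. Let $\mu_\beta$ be an extreme one. By the Hopf argument an invariant set is, modulo null sets, a union of unstable leaves, and the normalized restriction of $\mu_\beta$ to such a set lies in $\mc Q$. Hence $\mu_\beta$ is ergodic. It has full support by Lemma~\ref{lem:minimal}.

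\textbf{Step 4: the limit.} Perform this construction for $\mc J_u+t\beta$, and let $t\to0$ along a sequence for which the eigenmeasures, the forms $P$ and the invariant measures converge. The limit of the eigenmeasures is an eigenmeasure for $\mc J_u$, and the systems converge to the corresponding system. The latter thus gives the leafwise measures of the limit $\mu$ of the invariant measures.

Let $n$ and $P$ be the limiting data, let $L^u$ be the unstable leaf volume, and let $f=\tau(A_0)$. By \eqref{eq:n} and \eqref{eq:hol}, for every unit ball $D$ in an unstable leaf, $n(f^{-k}D)$ and $e^{-kP(A_0)}L^u(f^{-k}D)$ are comparable, with constants independent of $D$ and $k\geq0$. Let $K\subset O$ be a compact and an open subset of a plaque. Covering $f^kK$ by unit balls with bounded multiplicity, we get for large $k$
\[
n(K)\le Ce^{-kP(A_0)}L^u(O),\qquad L^u(K)\le Ce^{kP(A_0)}n(O).
\]
These inequalities force $P(A_0)=0$ and $n\le CL^u$. Hence $\mu=\srb$ by uniqueness.
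\end{proof}

\section{Foliations and affine coordinates}\label{sec:fol}

In this section and the next, we only assume that $E_u=E_1\oplus\dots\oplus E_d$ is a sum of \emph{oriented} invariant H\"older line bundles whose exponents $\chi_1,\dots,\chi_d$ for $\srb$ are pairwise non-proportional. Let $e_i^*$ be the positive H\"older $1$-form which has norm one on $E_i$ and vanishes on $E_0$, $E_s$ and the other lines. We define H\"older cocycles $J_i$ by
\[
\tau(A)^*e_i^*=e^{J_i(A,\cdot)}e_i^* .
\]
Then $\chi_i(A)=\int J_i(A,\cdot)\,d\srb$, and $\sum_iJ_i$ is cohomologous to $\mc J_u$. Replacing $A_0$ by a multiple, we may assume that $J_i(A_0,\cdot)>0$ for all $i$.

Choose $B\in\fa$ for which the slopes $a_i=\chi_i(B)/\chi_i(A_0)$ are distinct, and number the lines so that $a_1>\dots>a_d$. The elements $B_j=B-a_jA_0$ satisfy
\begin{equation}\label{eq:walls}
\chi_i(B_j)>0\ \text{ for }i<j,\qquad\chi_j(B_j)=0,\qquad\chi_i(B_j)<0\ \text{ for }i>j .
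\end{equation}
These signs hold only on average, and the elements near $B_j$ need not be Anosov. The following lemma replaces uniform hyperbolicity.

\begin{lemma}\label{lem:distortion}
Let $V$ be a subfoliation tangent to $\bigoplus_{i\in I}E_i$, let $S\subset V(x)$ be a closed ball centered at $x$, and let $K\in\R$. Among the $A\in\fa$ such that $J_i(A,x)\le K$ for all $i\in I$, the leaf diameter of $AS$ is bounded. For these $A$ and any H\"older cocycle $\beta$, the difference $\beta(A,y)-\beta(A,x)$ is bounded uniformly in $y\in S$.
\end{lemma}
\begin{proof}
Let $R$ be the radius of $S$ and let $\gamma$ be a path in $S$ of length at most $R$ starting from $x$. As long as $A\gamma$ stays within leaf distance $1$ of $Ax$, formula \eqref{eq:hol} gives $J_i(A,\cdot)\le K+C_S$ along $\gamma$, so that $A\gamma$ has length at most $Ce^{K+C_S}R$. If $K$ is so negative that this is less than $1$, then by continuity the bound holds for the whole path. In general, apply this to $A-tA_0$ for a fixed large $t$, and then apply $\tau(tA_0)$. The last claim follows from \eqref{eq:hol}.
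\end{proof}

\subsection{Integrating the lines}
On the leaf $W^u(x)$ consider the $1$-form $\eta^j_x=e^{J_j^u(x,\cdot)}e_j^*$. By \eqref{eq:hol},
\begin{equation}\label{eq:eta}
\tau(A)^*\eta^j_{Ax}=e^{J_j(A,x)}\eta^j_x,\qquad\eta^j_y=e^{-J_j^u(x,y)}\eta^j_x\quad\text{for }y\in W^u(x).
\end{equation}
We let $V_{d+1}$ and $U_0$ be the foliation by points.

\begin{prop}\label{prop:fol}
For each $j$, the bundles $\bigoplus_{i\ge j}E_i$, $\bigoplus_{i\le j}E_i$ and $E_j$ are tangent to subfoliations $V_j$, $U_j$ and $W_j$ of $W^u$. On the leaf $V_j(x)$ we have $\eta^j_x=d\xi_x$, where $\xi_x(x)=0$, the function $\xi_x$ is uniformly smooth on the unit ball, and $\xi_x(y)$ is continuous on $R_{V_j}$. Moreover $\xi_x$ maps each leaf of $W_j$ in $V_j(x)$ diffeomorphically onto $\R$, and its level sets are the leaves of $V_{j+1}$.
\end{prop}
\begin{proof}
We start from $V_1=W^u$ and construct the $V_j$ by induction. Assume that $V=V_j$ is known, and write $J=J_j$. We use uniformly smooth charts of the leaves centered at every point, and we scale the metric so that they contain the unit balls. For small $\eps>0$, the element $B'=B_j-\eps A_0$ satisfies $\chi:=\chi_j(B')<0$ and $\chi_i(B')<\chi$ for $i>j$.

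\textbf{Step 1: regular points.} Let $x$ be regular, let $S\subset V(x)$ be a ball centered at $x$, and put $x_n=(nB')x$. By Lemma~\ref{lem:distortion}, $J_i(nB',y)=n\chi_i(B')+o(n)$ uniformly for $y\in S$ and $i\ge j$. Hence, for $0\le l\le n$, the derivative of $\tau((n-l)B')$ along $V$ has norm at most $e^{(n-l)\chi+o(n)}$ on $(lB')S$. For large $n$, let $F_n$ be the map $\tau(nB')_{|S}$ read in the chart centered at $x_n$. Then for every $k$
\begin{equation}\label{eq:Fn}
\|F_n\|_{C^k}\le e^{n\chi+o(n)} .
\end{equation}
This is clear for $k\le1$. For $k\geq2$, the derivative $d^kF_{n+1}$ is the image of $d^kF_n$ under the derivative of $\tau(B')$, plus terms containing at least two derivatives of $F_n$ of order less than $k$. By induction these terms are at most $e^{2n\chi+o(n)}$, and summing the recursion gives \eqref{eq:Fn}.

Let $\ell_n$ be the linear function in the chart at $x_n$ whose differential at $x_n$ is $e_j^*$, and put $g_n=e^{-J(nB',x)}\ell_n\circ F_n$. The function $\ell_{n+1}\circ\tau(B')-e^{J(B',x_n)}\ell_n$ is uniformly smooth and vanishes to second order at $x_n$. Therefore
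\[
\|g_{n+1}-g_n\|_{C^k}\le e^{-n\chi+o(n)}e^{2n\chi+o(n)},
\]
and $g_n$ converges in every $C^k(S)$. On $E_i$ with $i>j$, the differential $dg_n$ tends to $0$, because $\chi_i(B')<\chi$. On the positive unit vector of $E_j(y)$ it equals $e^{J(nB',y)-J(nB',x)}(1+o(1))$, which tends to $e^{J^u(x,y)}$ by \eqref{eq:hol}. So $\eta^j_x$ has a smooth primitive $\xi_x$ on the whole leaf $V(x)$, and we take $\xi_x(x)=0$.

\textbf{Step 2: uniform bounds.} For regular $x$, let $\varphi_k(x)$ be the $C^k$ norm of $\xi_x$ on the unit ball. The function $\varphi_0$ is bounded, since $\eta^j_x$ is. Let $f=\tau(NA_0)$. By \eqref{eq:eta} we have $\xi_{fx}=e^{J(NA_0,x)}\xi_x\circ f^{-1}$, so for some $\Lambda,\nu>0$ and all large $N$
\[
\varphi_k(fx)\le C_ke^{(\Lambda-k\nu)N}\varphi_k(x)+C_{k,N}\,\varphi_{k-1}(x).
\]
Take $k>\Lambda/\nu$, then $N$ large, and use the interpolation inequality $\varphi_{k-1}\le\eps\varphi_k+C_\eps\varphi_0$. This gives $\varphi_k\circ f\le\frac12\varphi_k+C_k'$. By Poincar\'e recurrence, $\varphi_k\le2C_k'$ almost everywhere.

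As $\srb$ has full support and $\eta^j_x$ is continuous in $x$, the Arzel\`a--Ascoli theorem provides a uniformly smooth primitive of $\eta^j_x$ on the unit ball for every $x$. It extends to the whole leaf by \eqref{eq:eta}.

\textbf{Step 3: conclusion.} By \eqref{eq:eta},
\begin{equation}\label{eq:xi}
\xi_{Ax}\circ\tau(A)=e^{J_j(A,x)}\xi_x,\qquad\xi_y=e^{-J_j^u(x,y)}\big(\xi_x-\xi_x(y)\big)\quad\text{for }y\in V_j(x).
\end{equation}
The components of the level sets of the submersions $\xi_x$ thus form a subfoliation $V_{j+1}$ tangent to $\bigoplus_{i>j}E_i$. Replacing $B$ by $-B$, we obtain the $U_j$ in the same way. The foliations $V_j$ and $U_j$ are transverse inside $W^u$, and we let $W_j$ be their intersection.

The function $\xi_x$ is strictly monotone on $W_j(x)$, and the image of the unit ball of this leaf contains a fixed interval around $0$. Applying \eqref{eq:xi} with $A=-tA_0$, we see that $\xi_x(W_j(x))=\R$. By \eqref{eq:xi} the same holds for every leaf of $W_j$ in $V_j(x)$. Hence $V_j(x)$ is homeomorphic to the product of $\R$ and a level set, and the level sets are connected.
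\end{proof}

We therefore have \emph{product coordinates}
\begin{equation}\label{eq:coord}
V_j(x)\to\R\times V_{j+1}(x),\qquad y\mapsto\big(\xi_x(y),\,W_j(y)\cap V_{j+1}(x)\big).
\end{equation}
They depend continuously on $x$. In these coordinates, the maps $\tau(A)$ and the changes of base point within a leaf are product maps.

\subsection{The bundle of affine frames}\label{sec:frames}
Fix $j$, and write $J=J_j$. Let $\fa$ act on $\hM=\M\times\R$ by
\[
A(x,r)=(Ax,\,r-J(A,x)).
\]
Every orbit meets the compact set $\M\times\{0\}$. One may think of $(x,r)$ as the affine coordinate $e^r\xi_x$ on $W_j(x)$. A subfoliation $V$ of $W^*$, $*\in\{u,s\}$, lifts to $\hM$: the lifted leaf through $(x,r)$ is $\{(y,r+J^*(x,y)):y\in V(x)\}$. The lifted foliation is invariant by \eqref{eq:hol}.

Put $\delta_s(x,r)=(x,r+s)$. Let $u_t(x,r)$ be the point of the lifted $W_j$-leaf which lies above the point $y$ with $e^r\xi_x(y)=t$. By \eqref{eq:xi}, $u_t$ is a flow, $\delta_su_t\delta_{-s}=u_{e^st}$, and both flows commute with $\fa$. They define an action on $\hM$ of the group $\Aff$ of orientation preserving affine maps of $\R$, in which $\delta_s$ corresponds to the dilation by $e^s$ and $u_t$ to the translation by $-t$.

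\begin{lemma}\label{lem:wall}
Let $V$ be a subfoliation of $W^u$ or $W^s$, tangent to a sum of invariant H\"older line bundles whose exponents are all negative on some $Z\in\ker\chi_j$. Then every continuous $\fa$-invariant map from $\hM$ to a metric space is constant on the lifted leaves of $V$. This applies in particular to $V_{j+1}$ and $U_{j-1}$.
\end{lemma}
\begin{proof}
By continuity it suffices to consider $\hat x=(x,r)$ with $x$ regular, and a point $\hat y$ of its lifted leaf. Choose integers $k_n$ such that $A_n=nZ+k_nA_0$ has $J(A_n,x)$ bounded. By \eqref{eq:regular} we have $k_n=o(n)$, so the expansion of each line of $V$ under $\tau(A_n)$ at $x$ tends to $0$. By Lemma~\ref{lem:distortion}, or its stable version, the distance between $A_n\hat x$ and $A_n\hat y$ tends to $0$. These points stay in a compact set, and the claim follows. For the last sentence, take $Z=\pm B_j$ and use \eqref{eq:walls}.
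\end{proof}

\section{Product structure and cocycle rigidity}\label{sec:product}

\subsection{Splitting a system}
We now decompose the unstable measures of Proposition~\ref{prop:gibbs} into one-dimensional pieces. The point is that the pieces are defined everywhere and vary continuously.

\begin{prop}\label{prop:product}
Let $\mu$ be an ergodic invariant probability measure of full support, whose exponents along $E_1,\dots,E_d$ have strictly decreasing slopes. Assume that a system $m$ on $W^u$, with Jacobian $c$, gives the leafwise measures of $\mu$. Then there are systems $m^j$ on $W_j$ whose Jacobians satisfy $c_1+\dots+c_d=c$.
\end{prop}
\begin{proof}
Let $j<d$, and let $m$ now be a system on $V=V_j$ giving the leafwise measures of $\mu$. We show that for every $x$, in the coordinates \eqref{eq:coord},
\begin{equation}\label{eq:product}
m_x=m^j_x\otimes m'_x,
\end{equation}
where $m^j$ is a system on $W=W_j$ and $m'$ is a system on $V_{j+1}$. Then $m'$ gives the leafwise measures of $\mu$ along $V_{j+1}$, and the Jacobians of $m^j$ and $m'$ add up to that of $m$. The proposition follows by induction.

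Write $J=J_j$. Let $Z$ be the element $B_j$ formed with the slopes of $\mu$, so that \eqref{eq:walls} holds for the exponents of $\mu$. Let $G=\Z Z+\Z A_0$. Let $\lambda_x$ be the leafwise measures of $\mu$ along $W$, that is, the Radon measures on the leaves $W(x)$ which induce the conditional measures in every foliation box (see \cite[Section 3]{AVW}). There is a $G$-invariant set $X_0$ of full measure such that, for $x,y\in X_0$,
\begin{equation}\label{eq:leafwise}
\lambda_y\propto\lambda_x\ \text{ if }y\in W(x),\qquad\lambda_{Ax}\propto A_*\lambda_x\ \text{ if }A\in G .
\end{equation}
We normalize $(\xi_x)_*\lambda_x$ by the integral of a fixed bump function. By Lusin's theorem there are increasing compact sets $K_l\subset X_0$, with $\mu(K_l)\to1$, on which it depends continuously on $x$.

The quotient $\hM/\Z A_0$ has fundamental domain $\{0\le r<J(A_0,x)\}$. The element $Z$ acts on it and preserves the finite measure induced by $\mu\otimes dr$. Apply Birkhoff's theorem to this transformation. We find a set $X_1$ of full measure, consisting of $\mu$-regular points, with the following property. For $x\in X_1$ there are elements $A_n=nZ+k_nA_0\in G$ such that $J(A_n,x)$ is bounded and, for all large $l$, the set of $n$ with $A_nx\in K_l$ has density greater than $1/2$. We claim that
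\begin{equation}\label{eq:claim}
(\xi_x)_*\lambda_y\propto(\xi_x)_*\lambda_x\qquad\text{for }x,y\in X_1\text{ with }y\in V(x).
\end{equation}

Let $A_n$ and $A_n'=nZ+k_n'A_0$ be the sequences attached to $x$ and $y$. As in Lemma~\ref{lem:wall}, we have $J_i(A_n,x)\to-\infty$ for $i>j$. By Lemma~\ref{lem:distortion}, $J(A_n,y)$ is bounded. Since $J(A_n',y)$ is bounded too, so is $k_n-k_n'$. Choose $l$ and a subsequence along which
\[
A_nx\in K_l,\qquad A_n'y\in K_l,\qquad k_n-k_n'\text{ is constant},
\]
and along which $J(A_n,x)$, $A_nx$ and $A_ny$ converge, to $s$, $x_\infty$ and $y_\infty$ respectively. Both $x_\infty$ and $y_\infty$ lie in $X_0$. By the choice of $K_l$ and \eqref{eq:leafwise}, the leafwise measures at $A_nx$ and $A_ny$ converge, up to normalization, to those at $x_\infty$ and $y_\infty$.

Let $z$ be the point $W(x)\cap V_{j+1}(y)$. By Lemma~\ref{lem:distortion}, $A_nz$ stays at bounded distance from $A_nx$ in $W(A_nx)$, and the distance from $A_nz$ to $A_ny$ tends to $0$. Hence $y_\infty\in W(x_\infty)$, and $\lambda_{y_\infty}\propto\lambda_{x_\infty}$ by \eqref{eq:leafwise}. On the other hand, \eqref{eq:xi} shows that $(\xi_{x_\infty})_*\lambda_{x_\infty}$ and $(\xi_{x_\infty})_*\lambda_{y_\infty}$ are proportional to the images of $(\xi_x)_*\lambda_x$ and $(\xi_x)_*\lambda_y$ under the same dilation, of ratio $e^s$. This proves \eqref{eq:claim}.

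For almost every $x$, the set $X_1$ has full $m_x$-measure and the $\lambda_y$ are the conditional measures of $m_x$ along $W$. By \eqref{eq:claim} these conditional measures are all proportional in the coordinates \eqref{eq:coord}, so $m_x$ is a product measure. Being a product is a closed condition, since it is expressed by the identities
\[
m_x(f\otimes g)\,m_x(f'\otimes g')=m_x(f\otimes g')\,m_x(f'\otimes g).
\]
As $\mu$ has full support and $m$ is continuous, \eqref{eq:product} holds for every $x$. The two factors have full support and are unique up to scalars. They depend continuously on $x$ once $(\xi_x)_*m^j_x$ is normalized by a bump function. They satisfy (a) and (c) because changes of base point and the $\tau(A)$ are product maps.
\end{proof}

\subsection{Flat and non-flat systems}
Let $\mathfrak M$ be the metrizable space of Radon measures of full support on $\R$ modulo positive scalars, with the weak topology. The group $\Aff$ acts on it by push-forward. To a system $m^j$ on $W_j$ we associate the map
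\begin{equation}\label{eq:F}
F:\hM\to\mathfrak M,\qquad F(x,r)=(e^r\xi_x)_*m^j_x .
\end{equation}
It is continuous, $\fa$-invariant and $\Aff$-equivariant, and $F(\hM)=F(\M\times\{0\})$ is compact. We call $m^j$ \emph{flat} if $F$ is identically equal to the Lebesgue measure $\Leb$. By \eqref{eq:xi}, the Jacobian of a flat system is cohomologous to $J_j$.

\begin{lemma}\label{lem:free}
If $m^j$ is not flat, there is a neighbourhood of the identity in $\Aff$ in which no element other than the identity fixes a point of $F(\hM)$.
\end{lemma}
\begin{proof}
Otherwise there are non-trivial elements $g_n\to\mathrm{id}$ fixing points of the compact set $F(\hM)$. Passing to a subsequence and taking limits of powers of $g_n$, we find a one-parameter subgroup which fixes some point of $F(\hM)$. On an open orbit of this subgroup in $\R$, the corresponding measure has a positive continuous density. Translating and then dilating by larger and larger factors, we obtain $\Leb\in F(\hM)$.

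The set of $x$ with $F(x,0)=\Leb$ is thus non-empty. It is closed and invariant. It is saturated by $W_j$, by equivariance, and by $V_{j+1}$ and $U_{j-1}$, by Lemma~\ref{lem:wall}. Hence it is saturated by $W^u$. By Lemma~\ref{lem:minimal} it is $\M$, and $m^j$ is flat.
\end{proof}

\begin{prop}\label{prop:dichotomy}
If some H\"older cocycle is not trivial, then some $W_j$ carries a non-flat system. In that case the multiplier group of every periodic torus along $E_j$ is cyclic.
\end{prop}
\begin{proof}
Let $\beta$ be a non-trivial H\"older cocycle. By Proposition~\ref{prop:gibbs}, for small $t\neq0$ the slopes of $\mu_{\mc J_u+t\beta}$ are ordered like those of $\srb$. Proposition~\ref{prop:product} gives systems $m^j$ with
\[
c_1+\dots+c_d=\mc J_u+t\beta+P .
\]
If all of them were flat, the left side would be cohomologous to $\mc J_u$, and $\beta$ would be trivial. So some $m^j$ is not flat.

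If $p$ lies on a periodic torus $T$ and $A\in L(T)$, then $A(p,0)=\delta_{-J_j(A,p)}(p,0)$. Hence the dilations by the multipliers of $T$ fix $F(p,0)$. By Lemma~\ref{lem:free} they form a discrete, hence cyclic, group.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:cocycle}]
The hypotheses pass to finite covers. Indeed, the SRB measure of a cover projects to $\srb$, and multiplier groups are replaced by subgroups of finite index. Any finite cover is itself covered by one on which the $E_i$ are oriented, and there all H\"older cocycles are trivial by Proposition~\ref{prop:dichotomy}. Hence they are trivial on every finite cover.

In particular the logarithm of the Jacobian of $\tau(A)$ has the form $\ell(A)+g(Ax)-g(x)$. If $v$ is the Riemannian volume, $\tau(A)$ multiplies the measure $e^{-g}v$ by a constant, which must be $1$. So a multiple of $e^{-g}v$ is the SRB measure for both $A_0$ and $-A_0$. By the wavefront set characterization in \cite[Theorem 1]{GGW}, its wavefront set is conormal to both $W^{wu}$ and $W^{ws}$. It is therefore empty, and the measure is smooth.
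\end{proof}

\section{The rank one factor}\label{sec:factor}

In this section $\tau$ has simple spectrum and all the lines are oriented. We prove:

\begin{prop}\label{prop:factor}
If some $W_j$ carries a non-flat system, then case (2) of Theorem~\ref{thm:main} holds with $\M'=\M$.
\end{prop}

We write $E_+=E_j$, $W_+=W_j$ and $J=J_j$, and we keep the notation $\hM$, $\delta$, $u$, $F$. By (S2), at most one stable exponent is proportional to $\chi_j$. If there is one, we denote its line by $E_-$ and its cocycle by $J_-$. We choose $B$ so that two slopes, stable or unstable, coincide only when the exponents are proportional.

Proposition~\ref{prop:fol} applies to $E_s$ as well, with $-A_0$ in place of $A_0$: its proof only uses that $\srb$ is ergodic, has full support and has distinct slopes. Let $\mc N_1=V_{j+1}$ and $\mc N_2=U_{j-1}$. Let $\mc N_3$ and $\mc N_4$ be the subfoliations of $W^s$ tangent to the sums of the stable lines of slope larger, respectively smaller, than $a_j$. Lemma~\ref{lem:wall} applies to each $\mc N_k$, with $Z=\pm B_j$. If $E_-$ exists, it is tangent to a subfoliation $W_-$. The bundle $E_-\oplus T\mc N_3$ is then tangent to a subfoliation $V_-$, whose leaves carry functions $\zeta_x$ analogous to the $\xi_x$.

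By the local product structure and \eqref{eq:coord}, every point $y$ near $x$ is reached from $x$, uniquely and continuously, by short legs along
\begin{equation}\label{eq:legs}
W_-,\quad\mc N_3,\quad\mc N_4,\quad\text{an orbit},\quad W_+,\quad\mc N_1,\quad\mc N_2,
\end{equation}
in this order. The first leg is absent if $E_-$ does not exist.

\subsection{The topological factor}
Write $\hat x\equiv\hat y$ if every continuous $\fa$-invariant function on $\hM$ takes the same value at $\hat x$ and $\hat y$, and let $Y=\hM/\!\equiv$. It is the quotient of $\M\times\{0\}$ by a closed relation, so it is compact and metrizable. A continuous family of maps of $\hM$ commuting with $\fa$ descends to $Y$. In particular $\Aff$ acts on $Y$. The map $F$ factors through $Y$, and by Lemma~\ref{lem:wall} the lifted leaves of the $\mc N_k$ are mapped to points. The map $\pi_0:\M\to Y$, $x\mapsto[x,0]$, is onto and satisfies
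\begin{equation}\label{eq:pi0}
\pi_0(Ax)=\delta_{J(A,x)}\pi_0(x).
\end{equation}

\begin{lemma}\label{lem:nonconstant}
The line $E_-$ exists, and $F$ is not constant on any non-trivial interval of a lifted leaf of $W_-$.
\end{lemma}
\begin{proof}
Otherwise \eqref{eq:legs} shows that $F$ maps some open set $\Omega\subset\hM$ into a single orbit $\Aff\cdot\lambda$. The stabilizer $\Gamma$ of $\lambda$ is discrete by Lemma~\ref{lem:free}. The points of $\Omega$ lying above periodic points are dense, and their images are fixed by non-trivial dilations $\delta_s$. So $\Gamma$ contains an element which is not a translation. It then contains no non-trivial translation, because the conjugates of such a translation would accumulate at the identity. Hence $\Gamma$ is abelian, and its elements have a common fixed point $t_0\in\R$.

A point $g\lambda$ is fixed by a non-trivial $\delta_s$ only if $g(t_0)=0$. These points form a single closed orbit of $\delta$, which therefore contains $F(\Omega)$. But by Lemma~\ref{lem:free}, $F(\Omega)$ contains an injective continuous image of a $2$-disc. This is impossible in a circle.
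\end{proof}

We use $F$ to normalize the affine parameter on $W_-$. Let $\gamma_{\hat x}(s)$ be the point of the lifted $W_-$-leaf through $\hat x=(x,r)$ at which $\zeta_x=s$, and put
\[
D(\hat x,s)=\max_{|s'|\le|s|}\dist\big(F(\gamma_{\hat x}(s')),F(\hat x)\big).
\]
The function $\sup_sD(\cdot,s)$ is positive, lower semicontinuous and $\fa$-invariant. It is thus bounded below by some $2c>0$. Consequently
\[
N(\hat x)=\int_\R\max\big(c-D(\hat x,s),0\big)\,ds
\]
is finite, positive and continuous, and it satisfies $N(A\hat x)=e^{J_-(A,x)}N(\hat x)$. The maps
\[
v_s\hat x=\gamma_{\hat x}\big(sN(\hat x)\big)
\]
therefore commute with $\fa$ and descend to $Y$. They need not form a flow, but
\begin{equation}\label{eq:v}
v_sv_t\hat x=v_{t+\lambda s}\hat x,\qquad\delta_rv_s\hat x=v_{\lambda's}\delta_r\hat x,\quad\lambda'=N(\hat x)/N(\delta_r\hat x),
\end{equation}
where $\lambda=\lambda(t,\hat x)>0$ is continuous and $\fa$-invariant, and $\lambda(0,\hat x)=1$. We also have
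\begin{equation}\label{eq:N}
N(\delta_{-r}\hat x)\to0\qquad\text{as }r\to+\infty .
\end{equation}
Indeed, if $t$ is chosen with $J(-tA_0,x)=-r$, then $(-tA_0)\delta_{-r}\hat x$ stays in a compact set while $J_-(-tA_0,x)\to+\infty$.

\begin{lemma}\label{lem:charts}
There is $\eps>0$ such that, for every $y\in Y$, the map $\Phi_y(r,t,s)=\delta_ru_tv_sy$ is injective on $[-\eps,\eps]^3$ and its image is a neighbourhood of $y$. In particular $Y$ is a closed topological $3$-manifold, and the $\Phi_y$ are flow boxes for $\delta$.
\end{lemma}
\begin{proof}
By \eqref{eq:legs}, every point of $\hM$ close to $\hat x$ is equivalent to $\delta_ru_tv_s\hat x$ for some small $(r,t,s)$. So the preimage of $\Phi_y([-\eps,\eps]^3)$ in $\M\times\{0\}$ is a neighbourhood of the fiber of $y$. By compactness, the image of $\Phi_y$ is a neighbourhood of $y$.

Suppose that injectivity fails for every $\eps$. By Lemma~\ref{lem:free}, two distinct small parameters with the same image have different values of $s$. Using \eqref{eq:v}, we obtain $\hat x_n\in\hM$, elements $h_n\to\mathrm{id}$ of $\Aff$, and non-zero numbers $t_n\to0$ such that $h_nv_{t_n}\hat x_n\equiv\hat x_n$. Apply $\delta_{-r}$ with $r\ge0$:
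\[
(\delta_{-r}h_n\delta_r)\,v_{t_n(r)}\,\delta_{-r}\hat x_n\equiv\delta_{-r}\hat x_n,\qquad t_n(r)=t_nN(\hat x_n)/N(\delta_{-r}\hat x_n).
\]
The conjugates $\delta_{-r}h_n\delta_r$ tend to the identity uniformly in $r\ge0$, since their translation parts are multiplied by $e^{-r}$. Given $t>0$, for large $n$ we can choose $r$ with $|t_n(r)|=t$, by \eqref{eq:N}. Passing to a limit modulo $\fa$, we find $\hat x\in\M\times\{0\}$ with $v_{\pm t}\hat x\equiv\hat x$.

As the $v_s$ descend to $Y$, formula \eqref{eq:v} shows that the curve $s\mapsto F(v_s\hat x)$ is invariant under the affine map $s\mapsto\pm t+\lambda(\pm t,\hat x)s$. Now let $t\to0$. These affine maps are non-trivial and tend to the identity. Taking limits of their powers, we find a point $\hat x$ for which $s\mapsto F(v_s\hat x)$ is invariant under a one-parameter subgroup of $\Aff$. This curve is then constant on an interval, which contradicts Lemma~\ref{lem:nonconstant}.
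\end{proof}

\subsection{Transverse smoothness}
Let $Q$ be the space of local orbits of $\delta$ in a small flow box. It is a topological surface. The curves $t\mapsto u_ty$ and $s\mapsto v_sy$ project to two families of curves $\mc L_+$ and $\mc L_-$ in $Q$. By \eqref{eq:v} and the relations in $\Aff$, each family is a partition, and the parameter on each curve is well defined up to an affine change. Let $q$ be the composition of $\pi_0$ with the projection to $Q$.

\begin{lemma}\label{lem:smooth}
The local orbit spaces $Q$ carry smooth structures for which the holonomy maps of $\delta$ are smooth and the maps $q$ are smooth submersions. The kernel of $dq$ is the sum $E'$ of $E_0$ and of the lines other than $E_\pm$.
\end{lemma}
\begin{proof}
For nearby points $x,y\in\M$, we can write $\pi_0(y)=\delta_ru_tv_s\pi_0(x)$ with unique small numbers $r$, $t=t(x,y)$ and $s=s(x,y)$. Here $s$ vanishes if and only if the $W_-$-leg in \eqref{eq:legs} is trivial, and $t$ vanishes if and only if the $W_+$-leg is trivial. The local hypersurfaces
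\[
\mc G_+(x)=\{y:s(x,y)=0\},\qquad\mc G_-(x)=\{y:t(x,y)=0\}
\]
are the local preimages under $q$ of the curves of $\mc L_+$ and $\mc L_-$ through $q(x)$. They form two continuous foliations $\mc G_\pm$.

On $\mc G_+(x)$, the function $t(x,\cdot)$ is an affine parameter of the curve $\mc L_+(q(x))$ composed with $q$. It is constant along the orbits and along the $\mc N_k$. On each plaque of $V_j$ it is an affine function of $\xi$, with slope bounded above and below. By Proposition~\ref{prop:fol} and two applications of Journ\'e's theorem, it is a uniformly smooth submersion on each plaque of $W^{wu}$ in $\mc G_+(x)$. In the same way, using $V_-$ and \eqref{eq:v}, the function $s(x,\cdot)$ is a uniformly smooth submersion on each plaque of $W^{ws}$ in $\mc G_-(x)$. In particular the level sets of $q$ in the unstable and in the stable plaques form foliations $\mc N^u$ and $\mc N^s$ with uniformly smooth leaves.

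By \eqref{eq:legs}, $\mc G_+$ is the joint foliation of $W^{wu}$ and $\mc N^s$, and $\mc G_-$ is the joint foliation of $W^{ws}$ and $\mc N^u$. Hence $\mc G_\pm$ has uniformly smooth leaves, tangent to $E'\oplus E_\pm$. By Journ\'e's theorem again, $t(x,\cdot)$ is uniformly smooth on $\mc G_+(x)$ and $s(x,\cdot)$ is uniformly smooth on $\mc G_-(x)$. The differential of each has kernel $E'$. The fibers of $q$ are locally the intersections $\mc G_+(x)\cap\mc G_-(x)$, and they are tangent to $E'$.

Let $\Sigma\subset\M$ be a small smooth $2$-disc transverse to $E'$. Then $q_{|\Sigma}$ is a homeomorphism onto an open subset of $Q$, and we use its inverse as a chart. In this chart $\mc L_+$ and $\mc L_-$ are the traces of $\mc G_+$ and $\mc G_-$ on $\Sigma$. They are transverse foliations by uniformly smooth curves, on which the affine parameters are uniformly smooth coordinates.

The families $\mc L_\pm$ and their affine parameters are defined in terms of $Y$ alone, and they are preserved by the holonomy of $\delta$. So the transition map between two such charts, even if they come from distant points of $\M$ and are related by a holonomy map, is uniformly smooth along both families. It is smooth by Journ\'e's theorem. Finally, $q$ is uniformly smooth along $W^{wu}$ and $W^s$ in these charts, hence smooth. It is a submersion because it restricts to a diffeomorphism on each disc $\Sigma$.
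\end{proof}

\subsection{Smoothing the time}
In general the cocycle $J$ is not cohomologous to a smooth one, so the flow $\delta$ has to be reparametrized.

\begin{proof}[Proof of Proposition~\ref{prop:factor}]
\textbf{Step 1: a smooth flow on $Y$.} Take finitely many local sections $S_k$ of $\delta$, with the smooth structures of Lemma~\ref{lem:smooth}. Take smooth compactly supported functions $\phi_k\ge0$ on $S_k$, and $L>0$, such that every orbit segment of length $L$ meets some set $\{\phi_k>0\}$. For $y\in Y$, let $\omega_y$ be the locally finite measure on $\R$ which has an atom of mass $\phi_k(\delta_ry)$ at each time $r$ with $\delta_ry\in S_k$. Let $b:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-L]$, equal to $1$ on $[L,\infty)$, and strictly increasing in between. Then
\[
\varsigma(a,y)=\int\big(b(a-r)-b(-r)\big)\,d\omega_y(r)
\]
is a continuous cocycle over $\delta$, and $\varsigma(\cdot,y)$ is an increasing homeomorphism of $\R$. We define a flow $\psi$ by $\psi_{\varsigma(a,y)}y=\delta_ay$.

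Given $y_0\in Y$, choose a small section $S$ which meets the orbit of $y_0$ and is disjoint from the supports of the $\phi_k$. For $y$ near $y_0$, let $r_S(y)$ be the corresponding continuous hitting time, and put
\[
T_S(y)=\int\big(b(-r)-\mathbf 1_{\{r<r_S(y)\}}\big)\,d\omega_y(r).
\]
The integrand has compact support. The function $T_S$ is continuous, and $T_S(\psi_ay)=T_S(y)+a$ for small $a$. The difference of two such functions is locally a finite sum of terms $\pm\phi_k\circ h$, where $h$ is a holonomy map. It is therefore a smooth function on the local orbit space. Thus the $T_S$, together with the charts of the local orbit spaces, form a smooth atlas of $Y$, and $\psi$ is a smooth flow without fixed points.

\textbf{Step 2: a smooth projection.} Cover $\M$ by finitely many open sets, each mapped by $\pi_0$ into the domain of a function $T_k=T_{S}$ as above. Let $(\theta_k)$ be a smooth subordinate partition of unity, and let $\tilde T_k$ be smooth uniform approximations of $T_k\circ\pi_0$. Put
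\[
\pi_1(x)=\psi_{w(x)}\pi_0(x),\qquad w=\sum_k\theta_k\,(\tilde T_k-T_k\circ\pi_0).
\]
The transverse coordinates of $\pi_1$ are given by $q$. Its time coordinate in the $l$-th chart is
\[
T_l\circ\pi_1=\sum_k\theta_k\big(\tilde T_k+(T_l-T_k)\circ\pi_0\big),
\]
and $(T_l-T_k)\circ\pi_0$ is a smooth function of $q$. Hence $\pi_1$ is smooth. By \eqref{eq:pi0} we have $\pi_1(Ax)=\psi_{\sigma_1(A,x)}\pi_1(x)$ for a continuous cocycle $\sigma_1$, which is smooth since $\pi_1$ and $\psi$ are. Moreover $\sigma_1(RA_0,\cdot)>0$ for some large $R$. Put
\[
\pi(x)=\psi_{w_1(x)}\pi_1(x),\qquad w_1(x)=\frac1R\int_0^R\sigma_1(tA_0,x)\,dt .
\]
Then $\pi(Ax)=\psi_{\sigma(A,x)}\pi(x)$, where $\sigma$ is a smooth cocycle whose derivative in the direction $A_0$ at $A=0$ is $\sigma_1(RA_0,x)/R>0$. In particular $\pi$ is a submersion.

\textbf{Step 3: the time change.} Write $\fa=\R A_0\oplus\fa'$, and let $\ell$ be the first coordinate. The $\fa$-valued cocycle
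\[
\varphi(aA_0+A',x)=\sigma(aA_0+A',x)A_0+A'
\]
is, for each $x$, a diffeomorphism of $\fa$. So $\tau'(\varphi(A,x))x=\tau(A)x$ defines a smooth time change $\tau'$, and $\pi\circ\tau'(A)=\psi_{\ell(A)}\circ\pi$.

By Lemma~\ref{lem:smooth}, the normal bundle of $\psi$ at $\pi(x)$ is the sum of the images of $E_+(x)$ and $E_-(x)$. Since $\sigma(tA_0,x)$ is comparable to $t$, the linear Poincar\'e flow of $\psi$ contracts these two lines uniformly exponentially, in the past and in the future respectively. They thus depend only on $\pi(x)$ and form a hyperbolic splitting. A flow without fixed points on a closed manifold whose linear Poincar\'e flow is hyperbolic is Anosov \cite{Doe}.
\end{proof}

\section{Proof of the main results}\label{sec:end}

We first recall the theorem of Spatzier and Vinhage. A \emph{smooth rank one factor} of an action of $\fa$ on $\M$ is a smooth submersion of $\M$ onto a manifold $Y$ with a faithful, locally free action of a group $\R\times K$, where $K$ is a torus, which is equivariant with respect to a surjective homomorphism $\fa\to\R\times K$. The factor is \emph{Kronecker} if $Y$ is a torus on which $\R\times K$ acts transitively by translations. The main theorem of \cite{SV} states: \emph{a smooth, cone transitive, totally Cartan action, no finite cover of which has a non-Kronecker smooth rank one factor, is up to a finite cover smoothly conjugate to an affine action.}

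\begin{lemma}\label{lem:nofactor}
If every H\"older cocycle over $\tau$ is trivial, then no smooth time change of $\tau$ has a non-Kronecker smooth rank one factor.
\end{lemma}
\begin{proof}
Let $\pi:\M\to Y$ be a smooth rank one factor of a time change, and let $\psi$ be the flow of $\R\subset\R\times K$. Then $\pi(Ax)\in K\psi_{\sigma(A,x)}\pi(x)$, where $\sigma$ is a smooth cocycle over $\tau$ and each $\sigma(\cdot,x)$ is unbounded. For a smooth $K$-invariant function $f$ on $Y$,
\[
\beta(A,x)=\int_0^{\sigma(A,x)}f(\psi_t\pi(x))\,dt
\]
is a smooth cocycle. So there is $\ell_f\in\fa^*$ with $\beta(A,p)=\ell_f(A)$ whenever $Ap=p$.

The image of a periodic torus is a compact orbit in $Y$. Suppose that two tori $T_0,T_1$ have different images, and choose $f$ equal to $0$ on $\pi(T_0)$ and to $1$ on $\pi(T_1)$. From $T_0$ we get $\ell_f=0$. From $T_1$ we then get $\sigma(A,p)=0$ for $p\in T_1$ and $A\in L(T_1)$, so that $\sigma(\cdot,p)$ is bounded, a contradiction. Hence all periodic tori have the same image. As they are dense, $Y$ is a single compact orbit, and the factor is Kronecker.
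\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that some finite cover carries a non-trivial H\"older cocycle. Pass to a further cover on which all the lines are oriented. The cocycle remains non-trivial and the action still has simple spectrum. Propositions~\ref{prop:dichotomy} and~\ref{prop:factor} then give case (2).

Suppose now that every H\"older cocycle over every finite cover is trivial. Then the logarithm of the expansion of each line $E_i$ is cohomologous to the constant cocycle $\chi_i$. Hence every $A\in\fa$ outside the hyperplanes $\ker\chi_i$ is an Anosov element, whose stable bundle is the sum of the $E_i$ with $\chi_i(A)<0$. By (S2), the minimal non-trivial intersections of these stable bundles are the lines $E_i$. So $\tau$ is totally Cartan. By Lemma~\ref{lem:nofactor}, no finite cover has a non-Kronecker smooth rank one factor, and the theorem of Spatzier and Vinhage gives case (1).

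Finally, an Anosov flow is not a Kronecker factor, so the two cases exclude each other by Lemma~\ref{lem:nofactor}.
\end{proof}

Corollary~\ref{cor:cartan} follows, since Cartan actions have simple spectrum. The last assertion of Theorem~\ref{thm:cocycle} follows from its first assertion and the second paragraph of the proof above.

\begin{thebibliography}{KKRH11}

\bibitem[AVW15]{AVW} A. Avila, M. Viana and A. Wilkinson, \emph{Absolute continuity, Lyapunov exponents and rigidity I: geodesic flows}, J. Eur. Math. Soc. \textbf{17} (2015), 1435--1462.

\bibitem[CRH24]{CRH} P. D. Carrasco and F. Rodriguez Hertz, \emph{Equilibrium states for center isometries}, J. Inst. Math. Jussieu \textbf{23} (2024).

\bibitem[Doe87]{Doe} C. I. Doering, \emph{Persistently transitive vector fields on three-dimensional manifolds}, Dynamical systems and bifurcation theory, Pitman Res. Notes Math. Ser. 160 (1987), 59--89.

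\bibitem[DSVX]{DSVX} D. Damjanovi\'c, R. Spatzier, K. Vinhage and D. Xu, \emph{The Zimmer program for partially hyperbolic actions}, arXiv:2211.08195.

\bibitem[DX20]{DX} D. Damjanovi\'c and D. Xu, \emph{On classification of higher rank Anosov actions on compact manifold}, Israel J. Math. \textbf{238} (2020).

\bibitem[EK03]{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. \textbf{56} (2003), 1184--1221.

\bibitem[GGW]{GGW} Y. Guedes Bonthonneau, C. Guillarmou and T. Weich, \emph{SRB measures for Anosov actions}, arXiv:2103.12127.

\bibitem[Jou88]{Jou} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana \textbf{4} (1988), 187--193.

\bibitem[KKRH11]{KKRH} B. Kalinin, A. Katok and F. Rodriguez Hertz, \emph{Nonuniform measure rigidity}, Ann. of Math. \textbf{174} (2011), 361--400.

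\bibitem[KSa07]{KaSa} B. Kalinin and V. Sadovskaya, \emph{On the classification of resonance-free Anosov $\Z^k$ actions}, Michigan Math. J. \textbf{55} (2007), 651--670.

\bibitem[KSp07]{KaSp} B. Kalinin and R. Spatzier, \emph{On the classification of Cartan actions}, Geom. Funct. Anal. \textbf{17} (2007), 468--490.

\bibitem[KS94]{KS94} A. Katok and R. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES \textbf{79} (1994), 131--156.

\bibitem[KS96]{KS96} A. Katok and R. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 751--778.

\bibitem[Mar70]{Mar} G. A. Margulis, \emph{Certain measures associated with U-flows on compact manifolds}, Funct. Anal. Appl. \textbf{4} (1970), 55--67.

\bibitem[MS26]{MS} A. Maldonado and M. Son, \emph{Rigidity phenomena for time changes of products of Anosov flows}, arXiv:2606.04521.

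\bibitem[RH07]{RH} F. Rodriguez Hertz, \emph{Global rigidity of certain abelian actions by toral automorphisms}, J. Mod. Dyn. \textbf{1} (2007), 425--442.

\bibitem[RHW14]{RHW} F. Rodriguez Hertz and Z. Wang, \emph{Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. \textbf{198} (2014), 165--209.

\bibitem[SV24]{SV} R. Spatzier and K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. \textbf{37} (2024), 731--859.

\bibitem[Vin25]{Vin} K. Vinhage, \emph{Instability for rank one factors of product actions}, J. Mod. Dyn. \textbf{21} (2025), 607--620.

\end{thebibliography}

\end{document}
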